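\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Quantitative scattering bounds for the defocusing, $L^{2}$-critical, nonlinear Schr\"odinger equation when $d=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We prove that a solution of the defocusing, cubic Schr\"odinger equation on $\R^2$ with mass at most $M$, $M\ge1$, satisfies $\|u\|_{L^4_{t,x}}^4\le\exp(CM^C)$. This makes Dodson's scattering theorem effective. For radial data of any size we prove $\|u\|_{L^4_{t,x}}\le C\|u_0\|_{L^2}$, which is the Strichartz estimate of the free equation. We also show, without symmetry, that the $\dot H^s$ norms, $s>0$, grow at most by a factor polynomial in the mass.

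\section{Introduction}
The subject of this paper is the size of solutions to
\begin{equation}\label{nls}
iu_t+\Delta u=F(u)=|u|^2u,\qquad u(0)=u_0\in L^2(\R^2).
\end{equation}
The flow conserves the mass $\|u(t)\|_2^2$. Both the mass and the spacetime $L^4$ norm are unchanged by the scaling and Galilean symmetries
\begin{equation}\label{sym}
u\mapsto\lambda u(\lambda^2t,\lambda x),\qquad u\mapsto e^{ix\cdot\xi_0-it|\xi_0|^2}u(t,x-2t\xi_0).
\end{equation}

\begin{definition}[Scattering size]
Let $A(M)$ be the supremum of $\int_I\int|u|^4\,dx\,dt$ over all intervals $I$ and all solutions on $I$ of mass at most $M$.
\end{definition}

\noindent Killip, Tao and Visan \cite{KTV} proved global well-posedness and scattering for radial data, and Dodson \cite{D} proved it for all data. Dodson's argument shows that $A(M)<\infty$ for every $M$. Both proofs exclude a minimal counterexample, which is obtained by compactness \cite{TVZ}, and neither estimates $A(M)$. Recently Wang \cite{W} gave a direct proof of Dodson's theorem and extended it to Hamiltonian systems. The main theorems of \cite{W} also give no bound in terms of the mass. We know of no earlier explicit bound for large $M$, even for radial data. For the energy-critical problem, by contrast, there are exponential bounds for radial data \cite{Tao1}, building on \cite{B}, and tower-type bounds in general \cite{CKSTT2}. We prove the following results, in which $C$ is an absolute constant.

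\begin{theorem}\label{main}
For every $M\ge1$, $A(M)\le\exp(CM^C)$.
\end{theorem}

\begin{theorem}\label{radial}
If $u_0\in L^2(\R^2)$ is radial, then $\|u\|_{L^4(\R\times\R^2)}\le C\|u_0\|_{L^2(\R^2)}$.
\end{theorem}

\begin{theorem}\label{sobolev}
If $s>0$, $u_0\in H^s(\R^2)$, $\|u_0\|_2^2\le M$ and $M\ge1$, then
$$\sup_{t\in\R}\|u(t)\|_{\dot H^s}\le C_sM^{C(1+s)}\|u_0\|_{\dot H^s}.$$
\end{theorem}

\noindent\textbf{Remark:} For $M\ge1$ the radial datum $u_0=(M/\pi)^{1/2}e^{-|x|^2/2}$ has energy $E\le M^2$, and the virial identity gives $\|xu(t)\|_2^2=M+8Et^2$. Half of the mass thus stays in $|x|\le5$ while $|t|\le M^{-1/2}$, so $\|u\|_{L^4}^4\gtrsim M^{3/2}$. The radial scattering size therefore lies between $cM^{3/2}$ and $CM^2$. We do not determine its exact order, and we have not been able to decide whether $A(M)$ itself grows polynomially. The exponent in theorem \ref{main} is large, and we have not optimized it.\vspace{3mm}

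\noindent We do not use the theorem of \cite{D}. From the Cauchy theory we need only the following (see \cite{Caz}, \cite{CW}).

\begin{theorem}[Local theory]\label{local}
Each $u_0\in L^2$ has a unique maximal solution. On compact subintervals of its lifespan, this solution depends continuously on $u_0$ in $C_tL^2_x\cap L^4_{t,x}$. If its $L^4_{t,x}$ norm is finite, it is global and scatters. For small $\|u_0\|_2$, $\|u\|_{L^4_{t,x}}\lesssim\|u_0\|_2$. Schwartz data give global solutions, smooth in time with values in the Schwartz class.
\end{theorem}

\noindent It therefore suffices to prove our estimates for Schwartz solutions on compact intervals $I$. From now on $u$ is such a solution, its mass is at most $M$, and $M\ge1$. Implicit constants never depend on $u$, $I$ or $M$.\vspace{3mm}

\noindent\emph{Sketch of the proof:} A general solution has no frequency scale $N(t)$ or frequency center $\xi(t)$. In section three we instead measure the interaction Morawetz norm of $u$ on every frequency ball. Let $N(I)$ be the largest radius at which some ball carries a nontrivial amount of this norm. Section four proves a long time estimate above that radius. In section five we deduce that at \emph{every} time in $I$, pairs of frequencies at distance $M^{\pm C}N(I)$ carry mass at least $M^{-C}$. We also cut $I$ into $M^C$ intervals on which $N(I)$ is halved. By conservation of mass the cutting stops after $M^C$ generations, and this proves theorem \ref{main}.

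Section six treats radial solutions and is independent of sections two to five. In the variable $\log|x|$, (\ref{nls}) becomes a weighted one dimensional cubic equation. The conserved quantities of the unweighted equation then obey an exact identity, and their sum over an arithmetic progression of spectral parameters is almost monotone.\vspace{3mm}

\noindent Combining a long time estimate with a frequency localized interaction Morawetz estimate is the strategy of \cite{D}. The virial identity is that of Planchon and Vega \cite{PV} (see also \cite{CGT}), and the truncated energy comes from \cite{CKSTT1}. Bilinear estimates for frequency components of the nonlinear solution were closed by such identities in \cite{IT}, \cite{SZ} and \cite{W}. Of these, \cite{W} is closest to section four and theorem \ref{rigid}. Counting nested intervals against a conserved quantity goes back to \cite{B}. The functions $p,q,\theta$ and the functional $\mathcal A_\kappa$ of section six are, up to normalization, the diagonal Green's function and the perturbation determinant of \cite{KVZ}, \cite{HKV}. Bounded functions of the dilation generator were used as monotone quantities for linear equations in \cite{Sof}.

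\section{Bilinear estimates}
The Fourier transform is unitary, $\langle f,g\rangle=\int f\bar g$, and $\tau_hf=f(\cdot-h)$. Fix a smooth radial $0\le\varphi\le1$, equal to $1$ on $|\xi|\le1$ and to $0$ on $|\xi|\ge2$. Let $P_{\xi_0,\le N}$ have symbol $\varphi((\xi-\xi_0)/N)$, and write $P_{\le N}=P_{0,\le N}$ and $u_{\le N}=P_{\le N}u$. For functions on $I\times\R^2$ put
$$\|W\|_\pm=\||\nabla|^{\pm1/2}W\|_{L^2(I\times\R^2)},\qquad [v,w]=\sup_{h\in\R^2}\|v\,\tau_h\bar w\|_+.$$
The bracket is symmetric and subadditive in each argument, and $[v,k*w]\le\|k\|_1[v,w]$.

For a real function $G(t,x)$, let $\|G\|_\G$ be the supremum in $t$ of the sum of $\|G(t)\|_\infty$ and the norm of multiplication by $G(t)$ on $\dot H^{1/2}(\R^2)$. This norm is invariant under translation and dilation, and
\begin{equation}\label{conv}
\|k*G\|_\G\le\|k\|_{L^\infty_tL^1_x}\|G\|_\G.
\end{equation}
It is finite for Schwartz functions, by the fractional product rule and $\dot H^{1/2}\subset L^4$. It is finite for $x_j/|x|$, because the Riesz transforms are bounded on $L^2(\R^2,|\xi|d\xi)$ \cite{St}.

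\begin{definition}
A test operator at frequency $N$ is an operator
$$Tw=Gw\qquad\text{or}\qquad Tw=(iN)^{-1}\big(2G\partial_jw+(\partial_jG)w\big),$$
where $\|G\|_\G\le1$ and $\hat G(t)$ is supported in $|\xi|\le16N$. Taking the supremum over these operators, let
$$\mathcal R_N(f,w)=\sup_T\Big|\int_I\im\langle f,Tw\rangle dt\Big|,\qquad \|w\|_{S_N}^2=\|w\|_{L^\infty_tL^2_x}^2+\mathcal R_N((i\partial_t+\Delta)w,w).$$
\end{definition}

\noindent Taking $G$ to be a multiple of the indicator of a time interval shows that for any $t_0\in I$,
\begin{equation}\label{start}
\|w\|_{S_N}^2\lesssim\|w(t_0)\|_2^2+\mathcal R_N((i\partial_t+\Delta)w,w).
\end{equation}
If $\hat w$ is supported in $|\xi|\le2N$, then by (\ref{conv}), $Tw$ is a sum of at most two terms $G'\,(k*w)$ with $\|G'\|_\G+\|k\|_1\lesssim1$.

\begin{proposition}\label{bil}
(a) Let $N_1\le N_2$, and let $\hat w_i$ be supported in $|\xi|\le2N_i$. If $N_1<N_2/8$, assume also that $\hat w_2=0$ on $|\xi|<N_2/2$. Then
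$$[w_1,w_2]\lesssim N_1^{1/2}\|w_1\|_{S_{N_1}}\|w_2\|_{S_{N_2}}.$$
(b) If $\hat w$ is supported in $|\xi|\le2N$, $\|w\|_{L^\infty_tL^2_x}^2\le M$, and $(i\partial_t+\Delta)w=F(w)+e$, then
$$[w,w]^2\lesssim M^{3/2}\|\nabla w\|_{L^\infty_tL^2_x}+MN\,\mathcal R_N(e,w).$$
\end{proposition}

\noindent\emph{Proof:} Let $f_i=(i\partial_t+\Delta)w_i$, $\rho_i=|w_i|^2$, $J_i=\im(\bar w_i\nabla w_i)$, and
$$\mathcal M(t)=\iint\frac{x-y}{|x-y|}\cdot\big(J_1(x)\rho_2(y)-\rho_1(x)J_2(y)\big)dx\,dy.$$
Dropping the index, the local conservation laws are
$$\partial_t\rho=-2\nabla\cdot J+2\im(\bar wf),\qquad \partial_tJ=\tfrac12\nabla\Delta\rho-2\sum_l\partial_l\re(\partial_l\bar w\nabla w)+\re(\bar f\nabla w-\bar w\nabla f).$$
The Hessian of $|z|$ is $\frac12\int_{S^1}\omega\otimes\omega\,\delta(z\cdot\omega)d\omega$. Integrating by parts as in \cite{PV}, the terms of $\mathcal M'$ that do not contain $f_1,f_2$ add up to
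$$\mathcal Q=\int_{S^1}\iiint|\partial_s\Gamma_\omega|^2\,d\sigma\,d\sigma'\,ds\,d\omega,\qquad \Gamma_\omega(s,\sigma,\sigma')=w_1(s\omega+\sigma\omega^\perp)\bar w_2(s\omega+\sigma'\omega^\perp).$$
As a kernel in $(\sigma,\sigma')$, $\partial_s\Gamma_\omega$ has rank at most two, so its trace is at most $\sqrt2$ times its Hilbert--Schmidt norm. This trace is the derivative of the Radon transform of $w_1\bar w_2$. The Plancherel formula for the Radon transform gives the first inequality below, and Bernstein's inequality in $\sigma$ gives the second:
\begin{equation}\label{Q}
\||\nabla|^{1/2}(w_1\bar w_2)\|_2^2\lesssim\mathcal Q,\qquad\|\nabla(w_1\bar w_2)\|_2^2\lesssim N_1\mathcal Q.
\end{equation}

The terms of $\mathcal M'$ containing $f_1$ are of two kinds. The first is $\im\langle f_1,Gw_1\rangle$, with $G$ a convolution of $x_j/|x|$ and a component of $J_2$. The second is $\re\langle f_1,2G\partial_jw_1+(\partial_jG)w_1\rangle$, with $G=(x_j/|x|)*\rho_2$. As long as $\hat f_1$ is supported in $|\xi|\le6N_1$, we may replace $G$ by $P_{\le8N_1}G$. By (\ref{conv}) the time integral of these terms is $O(N_2\|w_2\|^2_{L^\infty_tL^2_x}\mathcal R_{N_1}(f_1,w_1))$. The terms containing $f_2$ are treated in the same way. Since $|\mathcal M|\lesssim N_2\|w_1\|_2^2\|w_2\|_2^2$,
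$$\int_I\mathcal Q\,dt\lesssim N_2\|w_1\|_{S_{N_1}}^2\|w_2\|_{S_{N_2}}^2.$$
If $N_1\ge N_2/8$ use the first part of (\ref{Q}). Otherwise $w_1\bar w_2$ has frequency $\sim N_2$, and we use the second part. Translating $w_2$ proves (a).

For (b) take $w_1=w$ and $w_2=\tau_hw$. The forcing terms $F(w_i)$ contribute
$$\frac12\iint\frac{\rho_1(x)^2\rho_2(y)+\rho_1(x)\rho_2(y)^2}{|x-y|}dx\,dy\ge0$$
to $\mathcal M'$. The terms containing $e$ are estimated as above, and $|\mathcal M|\lesssim M^{3/2}\|\nabla w\|_2$. $\Box$

\begin{lemma}\label{pot}
Let $P$ be $P_{\le N}$ or $P_{\le N}-P_{\le N/2}$, and write $\mathcal C_Vv=P(Vv)-VPv$. Then
\begin{equation}\label{p1}
\Big|\int_I\langle\mathcal C_Vv,Gw\rangle dt\Big|\lesssim N^{-1}\|G\|_\G\|V\|_+[v,w].
\end{equation}
If $V$ is real, then
\begin{equation}\label{p2}
\mathcal R_N(Vw,w)\lesssim N^{-1}\|V\|_+[w,w].
\end{equation}
If the support of $\hat v$ is at distance $\gtrsim K$ from the supports of $\hat w$ and of the symbol of $P$, then for complex $V$,
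\begin{equation}\label{p3}
\Big|\int_I\langle P(Vv),Gw\rangle dt\Big|\lesssim K^{-1}\|G\|_\G\|V\|_+[v,w].
\end{equation}
\end{lemma}

\noindent\emph{Proof:} Let $k$ be the kernel of $P$. Then $\mathcal C_Vv=\int k(h)(\tau_hV-V)\tau_hv\,dh$. Also $\|\tau_hV-V\|_-\le|h|\|V\|_+$ and $\|G\bar w\,\tau_hv\|_+\le\|G\|_\G[v,w]$. This gives (\ref{p1}). For (\ref{p2}), $\im\langle Vw,Tw\rangle$ equals either $0$ or $N^{-1}\int V\partial_j(G|w|^2)$. For (\ref{p3}), let $\Phi=P(Gw)$, so that $|\Phi|\le\|G\|_\infty|k|*|w|$. The support conditions give
$$\|v\bar\Phi\|_-\lesssim K^{-1/2}\|v\bar\Phi\|_{L^2_{t,x}}\lesssim K^{-1/2}\|G\|_\infty\sup_h\|v\,\tau_h\bar w\|_{L^2_{t,x}}\lesssim K^{-1}\|G\|_\infty[v,w].\quad\Box$$

\section{A quantity adapted to the long time estimate}
In sections three to five, $N$, $K$, $L$ denote powers of two. Let $\omega_N(h)=N^2(1+N^2|h|^2)^{-2}$.

\begin{definition}
With $U=P_{\xi_0,\le N}u$, let
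$$\alpha(N,\xi_0;I)^2=\frac1N\int_{\R^2}\omega_N(h)\|U\,\tau_h\bar U\|_+^2\,dh.$$
\end{definition}

\noindent The symmetries (\ref{sym}), with $\lambda$ dyadic, only relabel $N$, $\xi_0$ and $I$. The quantity $\alpha^2$ is the integral over $I$ of a nonnegative function of time. Also $\alpha(N,\xi_0;I)\lesssim N^{-1/2}[u,u]$, so $\alpha\to0$ uniformly in $\xi_0$ as $N\to\infty$.

\begin{lemma}\label{comp}
Let $N_1\le N$. Suppose $|k_i|\lesssim\omega_{N_1}$ and $\hat k_i$ is supported in $|\xi-\xi_0|\le N$, and let $v_i=k_i*u$ for $i=1,2$. Then
$$\|v_1\bar v_2\|_+^2+\int\omega_{N_1}(h)\|v_1\tau_h\bar v_2\|_+^2dh\lesssim(N/N_1)^2N\alpha(N,\xi_0;I)^2.$$
In particular,
\begin{equation}\label{up}
\alpha(N_1,\xi_1;I)\lesssim(N/N_1)^{3/2}\alpha(N,\xi_0;I)\qquad\text{if }|\xi_1-\xi_0|+2N_1\le N.
\end{equation}
\end{lemma}

\noindent\emph{Proof:} We have $v_i=k_i*U$ and $\omega_{N_1}*\omega_{N_1}\lesssim\omega_{N_1}\le(N/N_1)^2\omega_N$. By the Minkowski and Cauchy--Schwarz inequalities, $\|v_1\tau_h\bar v_2\|_+^2\lesssim\int\omega_{N_1}(h-z)\|U\tau_z\bar U\|_+^2dz$. The lemma follows. $\Box$\vspace{3mm}

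\noindent The next result is a nonlinear form of the refined Strichartz estimates of \cite{MVV}, \cite{BV}. It uses two known facts. First, by \cite{Tao2}, if $\hat f,\hat g$ are supported in a ball of radius $O(1)$ and their supports are at distance $\gtrsim1$, then
\begin{equation}\label{tao}
\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^{7/4}(\R\times\R^2)}\lesssim\|f\|_2\|g\|_2.
\end{equation}
Second, $V^{4/3}_\Delta\subset U^{3/2}_\Delta$ (see \cite{HHK}). That is, if $e^{-it\Delta}u(t)$ is continuous in $L^2$, with supremum and $\frac43$-variation at most $1$, then $u$ is a linear combination, with coefficients of $\ell^1$ norm $O(1)$, of atoms $\sum_j1_{I_j}(t)e^{it\Delta}f_j$. Here the intervals $I_j$ are disjoint and $\sum_j\|f_j\|_2^{3/2}\le1$.

\begin{proposition}\label{base}
There is $c>0$ such that if $\alpha(N,\xi;I)\le cM^{-3}$ for all $N$ and $\xi$, then $\|u\|_{L^4(I\times\R^2)}\le1$.
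\end{proposition}

\noindent\emph{Proof:} If not, shrink $I$ so that $\|u\|_{L^4(I\times\R^2)}=1$. Up to a constant,
$$\|u(t)\|_4^4=\iiint\hat u(\xi+a)\,\overline{\hat u(\xi)}\,\hat u(\xi+b)\,\overline{\hat u(\xi+a+b)}\,d\xi\,da\,db.$$
Insert $1=\sum_N\big(\varphi(\frac aN)\varphi(\frac bN)-\varphi(\frac{2a}N)\varphi(\frac{2b}N)\big)$. By symmetry in $a$ and $b$, the summand may be replaced by $(\varphi(\frac aN)-\varphi(\frac{2a}N))(\varphi(\frac bN)+\varphi(\frac{2b}N))$. If $k_N$ is the kernel of $P_{\le N}+P_{\le N/2}$, this gives
$$\|u(t)\|_4^4=\sum_N\int k_N(h)\big\langle(P_{\le N}-P_{\le N/2})(u\tau_h\bar u),u\tau_h\bar u\big\rangle dh.$$
For each $N$ write $u=\sum_Qu_Q$, using a smooth partition of unity subordinate to the doubles of a grid of frequency squares $Q$ of side $N/128$. Write $Q\sim Q'$ if their centers are at distance between $N/4$ and $4N$. Each nonzero term of the expansion consists of two such pairs, within $O(N)$ of each other. Therefore
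$$1\lesssim\sum_N\sum_{Q\sim Q'}d(u_Q,u_{Q'})^2,\qquad d(v,w)^2=\int\omega_N(h)\|v\,\tau_h\bar w\|_{L^2(I\times\R^2)}^2dh.$$
Since $u_Q\tau_h\bar u_{Q'}$ has frequency $\sim N$, lemma \ref{comp} gives $d(u_Q,u_{Q'})\lesssim cM^{-3}$. So for small $c$ we reach a contradiction if
\begin{equation}\label{sum}
\sum_N\sum_{Q\sim Q'}d(u_Q,u_{Q'})^{3/2}\lesssim M^{3/2}.
\end{equation}

Interpolate (\ref{tao}) with the trivial $L^\infty_{t,x}$ bound by $\|\hat f\|_1\|\hat g\|_1$, and use (\ref{sym}). With $r=16/9$ this gives
$$d(e^{it\Delta}f_Q,e^{it\Delta}g_{Q'})\lesssim c_Q(f)c_{Q'}(g),\qquad c_Q(f)=N^{1-2/r}\|\hat f\|_{L^r(2Q)}.$$
If $\|f\|_2=1$, splitting $\hat f$ at height $1/N$ gives
$$\sum_N\sum_Qc_Q(f)^3\lesssim\Big(\sum_NN^{r-2}\int_{|\hat f|>1/N}|\hat f|^r\Big)^{3/r}+\sum_NN\int_{|\hat f|\le1/N}|\hat f|^3\lesssim1.$$
Hence, for two free solutions, the sum in (\ref{sum}) is $O(\|f\|_2^{3/2}\|g\|_2^{3/2})$. Since $d^{3/2}$ is subadditive under partitions of $I$, the sum is $O(1)$ for two atoms. By Duhamel's formula and the dual Strichartz estimate, the $\frac43$-variation of $e^{-it\Delta}u(t)$ is $\lesssim\|F(u)\|_{L^{4/3}(I\times\R^2)}=1$. The atomic decomposition now proves (\ref{sum}). $\Box$

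\section{Long time estimate}
Let $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. Fix $t_0\in I$. For $N\ge1$ set
$$u_N=P_Nu,\quad c_N=\|u_N(t_0)\|_2,\quad b_N=\|u_N\|_{S_N},\quad\beta_N=\sum_{K\ge1}\min\Big(\frac KN,\frac NK\Big)^{1/2}b_K.$$
Since $u$ is Schwartz, $b_N$ is finite and rapidly decreasing. By proposition \ref{bil},
\begin{equation}\label{bb}
[u_N,u_K]\lesssim\min(N,K)^{1/2}b_Nb_K.
\end{equation}
Throughout this section we assume that for some $\delta\le1$,
\begin{equation}\label{hyp}
\alpha(N,0;I)\le\delta\qquad\text{for all }N\ge1.
\end{equation}

\begin{lemma}\label{far}
Let $N\ge1$, let $P$ be $P_N$ or $P_{\le N}$, and let $\hat w$ be supported in $|\xi|\le2N$. Then
$$\Big|\int_I\big\langle P\big(F(u)-F(u_{\le32N})\big),Gw\big\rangle dt\Big|\lesssim\delta\|G\|_\G\sum_{K\ge8N}K^{-1/2}[u_K,w].$$
\end{lemma}

\noindent\emph{Proof:} For $K\ge64N$ let $v=u_{\le K}$, $v'=u_{\le K/2}$ and $\ell=u_{\le K/16}$. Then
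$$F(v)-F(v')=(v+\ell)\bar v\,(v-\ell)-(v'+\ell)\bar v'\,(v'-\ell)+\ell^2\bar u_K.$$
The last term has frequency at least $K/4$, so $P$ annihilates it. By lemma \ref{comp}, $\|(v+\ell)\bar v\|_++\|(v'+\ell)\bar v'\|_+\lesssim\delta K^{1/2}$. The factors $v-\ell$ and $v'-\ell$ have frequency at least $K/16$, while $2N\le K/32$. By (\ref{p3}), the first two terms contribute $O(\delta\|G\|_\G K^{-1/2}\sum_{K/8\le K'\le K}[u_{K'},w])$. Sum in $K$. $\Box$

\begin{lemma}
We have
\begin{align}
b_N&\lesssim c_N+\delta\beta_N&&(N\ge1),\label{r1}\\
b_N&\lesssim c_N+(\delta+\beta_N^2)\sum_{K\ge N/8}(N/K)^{1/2}b_K&&(N\ge16).\label{r2}
\end{align}
\end{lemma}

\noindent\emph{Proof:} By (\ref{start}) we must estimate $\mathcal R_N(P_NF(u),u_N)$. Let $P=P_N$, $v=u_{\le32N}$ and $V=|v|^2$. Lemma \ref{comp} gives $\|V\|_+\lesssim\delta N^{1/2}$. By lemma \ref{far} and (\ref{bb}), $F(u)-F(v)$ contributes $O(\delta b_N\sum_{K\ge8N}(N/K)^{1/2}b_K)$. Next, $P_NF(v)=\mathcal C_Vv+Vu_N$. By (\ref{p1}), (\ref{p2}) and (\ref{bb}), this contributes $O(\delta b_N\beta_N)$. Thus $b_N^2\lesssim c_N^2+\delta b_N\beta_N$, which is (\ref{r1}).

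For (\ref{r2}) let $\ell=u_{\le N/16}$ and $\tilde b=\sum_{N/8\le K\le32N}b_K$. Since $P_NF(\ell)=0$ and $P_N(v-\ell)=u_N$,
$$P_NF(v)=\mathcal C_V(v-\ell)+Vu_N+P_N\big((V-|\ell|^2)\ell\big).$$
The first two terms contribute $O(\delta b_N\tilde b)$. By (\ref{bb}),
$$\|V-|\ell|^2\|_+\le[v-\ell,v]+[v-\ell,\ell]\lesssim N^{1/2}\beta_N\tilde b,\qquad[\ell,u_N]\lesssim N^{1/2}\beta_Nb_N.$$
So by (\ref{p3}) the third term contributes $O(\beta_N^2b_N\tilde b)$. $\Box$\vspace{3mm}

\noindent Let $\mu_t$ be the measure $|\hat u(t,\xi)|^2d\xi$.

\begin{theorem}[Long time estimate]\label{long}
There are absolute constants $\delta_0,c_0>0$ with the following property. If (\ref{hyp}) holds with $\delta=\delta_0$, then $b_N\lesssim M^{1/2}$. If moreover $0<\eta\le c_0M^{-4}$ and $\mu_{t_0}\{\eta\le|\xi|\le1/\eta\}\le\eta$, then
$$b_N\lesssim M^{41}\big(N^{-20}+(\eta N)^{1/4}\big)\qquad(N\ge1).$$
\end{theorem}

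\noindent\emph{Proof:} Suppose $\gamma_N>0$ and $\gamma_K\le\max(K/N,N/K)^{1/4}\gamma_N$ for all $K,N$. Then $\beta_N\lesssim\gamma_N\sup_K(b_K/\gamma_K)$. For small $\delta_0$, (\ref{r1}) therefore gives
\begin{equation}\label{env}
c_N\lesssim\gamma_N\text{ for all }N\quad\Longrightarrow\quad b_N+\beta_N\lesssim\gamma_N\text{ for all }N.
\end{equation}
The choice $\gamma_N=M^{1/2}$ proves the first claim.

Under the second hypothesis, $c_N\lesssim M^{1/2}(\eta N)^{1/4}$ for $N\ge2$. Hence
\begin{equation}\label{first}
b_N+\beta_N\lesssim M^{1/2}\big(N^{-1/4}+(\eta N)^{1/4}\big).
\end{equation}
So $\beta_N^2\le\delta_0$ for $N_0\le N\le(\eta N_0)^{-1}$, where $N_0\ge16$ is a large multiple of $\delta_0^{-2}M^2$. Choose $c_0$ so that $\eta\le N_0^{-2}$. Let
$$\tilde\gamma_N=M^{1/2}\big((N_0/N)^{20}+(\eta N)^{1/4}\big),\qquad\sigma=\sup_N b_N/\tilde\gamma_N.$$
For $N<N_0$ the first claim gives $b_N\lesssim\tilde\gamma_N$. For $N>(\eta N_0)^{-1}\ge\eta^{-1/2}$ the same follows from (\ref{first}). In the remaining range (\ref{r2}) gives $b_N\lesssim(1+\delta_0\sigma)\tilde\gamma_N$. None of these constants depends on $\delta_0$, so $\sigma\lesssim1$ if $\delta_0$ is small. $\Box$

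\section{Rigidity}
The following theorem replaces the exclusion of both the cascade and the quasisoliton in \cite{D}. Its second hypothesis concerns a single time.

\begin{theorem}\label{rigid}
Let $0<\eta<1$. Suppose that $\alpha(N,\xi_0;I)\le\delta_0$ for all $N\ge N_1$, and that for some $t_0\in I$,
$$\mu_{t_0}\{\xi:\eta N_1\le|\xi-\xi_0|\le N_1/\eta\}\le\eta.$$
Then $\alpha(N_1,\xi_0;I)\lesssim M^{22}\eta^{1/25}$.
\end{theorem}

\noindent\emph{Proof:} By (\ref{sym}) take $N_1=1$ and $\xi_0=0$. We may assume that $\eta M^4$ is small, since otherwise the conclusion follows from $\alpha\le\delta_0$. Choose $L\sim\eta^{-1/100}$ with $16\le L\le1/(2\eta)$. By theorem \ref{long},
$$\epsilon:=\sum_{K\ge L/8}(L/K)^{1/2}b_K\lesssim M^{41}L^{-20}.$$
Let $P=P_{\le L}$, $w=Pu$, $v=u_{\le32L}$, $\ell=u_{\le L/16}$, $V=|v|^2$ and $W=V-|w|^2$. Since $\mathcal C_{|\ell|^2}\ell=0$, we have $(i\partial_t+\Delta)w=F(w)+e$, where
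$$e=e_1+Ww,\qquad e_1=P\big(F(u)-F(v)\big)+\mathcal C_V(v-\ell)+\mathcal C_{V-|\ell|^2}\ell.$$
By (\ref{bb}) and $b_N\lesssim M^{1/2}$, for $z,z'\in\{v,w,\ell\}$ and $K\ge L/8$,
$$[z,z']\lesssim ML^{1/2},\qquad[u_K,z]\lesssim M^{1/2}L^{1/2}b_K.$$
Consequently $[v-\ell,w]+\|W\|_++\|V-|\ell|^2\|_+\lesssim M^{1/2}L^{1/2}\epsilon$. Also $\|V\|_+\lesssim L^{1/2}$. Lemmas \ref{pot} and \ref{far} now give
\begin{equation}\label{err}
\Big|\int_I\langle e_1,G\,(k*w)\rangle dt\Big|\lesssim M^{3/2}\epsilon\|G\|_\G\|k\|_1,\qquad\mathcal R_L(e,w)\lesssim M^{3/2}\epsilon.
\end{equation}

Let $E(w)=\frac12\|\nabla w\|_2^2+\frac14\|w\|_4^4$. Since $W$ is real,
$$\frac d{dt}E(w)=\im\langle e_1,-\Delta w+|w|^2w\rangle+\int\nabla W\cdot\im(w\nabla\bar w).$$
Here $\Delta w=L^2k*w$ with $\|k\|_1\lesssim1$. Also $|w|^2=P_{\le4L}|w|^2$, so (\ref{conv}) gives $\||w|^2\|_\G\lesssim ML^2$. The weight $G$ in (\ref{err}) may include the indicator of any subinterval of $I$. The time integral of the last term is $O(L\|W\|_+[w,w])$. Therefore
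$$\sup_{t\in I}|E(w(t))-E(w(t_0))|\lesssim M^{5/2}L^2\epsilon.$$
By the Gagliardo--Nirenberg inequality and the hypothesis at $t_0$,
$$E(w(t_0))\lesssim M\|\nabla w(t_0)\|_2^2\lesssim M(M\eta^2+L^2\eta).$$
Hence $\|\nabla w\|_{L^\infty_tL^2_x}\lesssim M^{22}L^{-9}$. Proposition \ref{bil}(b) and (\ref{err}) give $[w,w]^2\lesssim M^{44}L^{-9}$. Finally $P_{\le1}u=P_{\le1}w$, so $\alpha(1,0;I)\lesssim[w,w]\lesssim M^{22}\eta^{1/25}$. $\Box$\vspace{3mm}

\noindent Now fix $\epsilon_0=cM^{-3}$, with $c$ a small absolute constant.

\begin{definition}
Let $N(I)$ be the largest $N$ for which $\sup_\xi\alpha(N,\xi;I)>\epsilon_0$. If there is no such $N$, let $N(I)=0$.
\end{definition}

\begin{lemma}\label{step}
There are $0<\eta<\frac12$ and an integer $n$, depending only on $M$, with $n+\eta^{-1}\le CM^C$, such that the following hold whenever $N(I)>0$.
\begin{enumerate}
\item For every $t\in I$, $(\mu_t\times\mu_t)\{(\xi,\xi'):\eta N(I)\le|\xi-\xi'|\le N(I)/\eta\}\ge\eta$.
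\item $I$ can be partitioned into $n$ intervals $I'$ with $N(I')\le N(I)/2$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof:} Rescale so that $N(I)=1$. Then $\alpha(N,\xi;I)\le\epsilon_0$ for $N\ge2$, and $\alpha(1,\xi;I)\lesssim\epsilon_0$ by (\ref{up}). So the first hypothesis of theorem \ref{rigid} holds for every center and every $N_1\ge1$. Let $\Sigma=\{\xi:\alpha(1,\xi;I)>\epsilon_0\}$, which is nonempty. Let $\eta_1$ be a power of two comparable to a small multiple of $(M^{-22}\epsilon_0)^{25}$. By theorem \ref{rigid},
\begin{equation}\label{ball}
\mu_t(B(\xi_1,1/\eta_1))>\eta_1\qquad\text{for all }\xi_1\in\Sigma,\ t\in I.
\end{equation}
Fix $\xi_1\in\Sigma$ and let $N_2=4/\eta_1$. For each $\xi\in B(\xi_1,1/\eta_1)$, (\ref{up}) gives $\alpha(N_2,\xi;I)\gtrsim\eta_1^{3/2}\epsilon_0$. Let $\eta_2$ be a small multiple of $(M^{-22}\eta_1^{3/2}\epsilon_0)^{25}$. By theorem \ref{rigid} again,
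$$\mu_t\{\xi':\eta_2N_2\le|\xi-\xi'|\le N_2/\eta_2\}>\eta_2.$$
Integrating over $\xi\in B(\xi_1,1/\eta_1)$ against $\mu_t$ proves the first claim, with $\eta=\eta_1\eta_2/4$.

For the second claim take a maximal $2/\eta_1$-separated set $\{\xi_j\}\subset\Sigma$. By (\ref{ball}) it has at most $M/\eta_1$ elements. By (\ref{up}), for every $\xi\in\Sigma$ and $I'\subset I$,
$$\alpha(1,\xi;I')^2\lesssim\eta_1^{-3}\sum_j\alpha(N_2,\xi_j;I')^2.$$
The sum is the integral over $I'$ of a fixed nonnegative function, and for $I'=I$ it is at most $M\epsilon_0^2/\eta_1$. Divide $I$ into $n$ intervals carrying equal shares of it, with $n$ a large multiple of $M\eta_1^{-4}$. On each of them $\alpha(1,\xi;I')\le\epsilon_0$ for $\xi\in\Sigma$. For $\xi\notin\Sigma$, and for $N\ge2$, the bound $\alpha\le\epsilon_0$ is inherited from $I$. $\Box$\vspace{3mm}

\noindent\emph{Proof of theorem \ref{main}:} Starting from a compact interval $I_0$, repeatedly partition every interval $I$ with $N(I)>0$ by lemma \ref{step}. Suppose $I_0\supset I_1\supset\dots\supset I_{m-1}$ belong to successive generations and all have $N(I_k)>0$. Choose $t\in I_{m-1}$. The numbers $N(I_k)$ are distinct powers of two, so a pair $(\xi,\xi')$ satisfies $\eta N(I_k)\le|\xi-\xi'|\le N(I_k)/\eta$ for at most $1+2\log_2\eta^{-1}$ values of $k$. By the first part of lemma \ref{step},
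$$m\le m_0:=M^2\eta^{-1}(1+2\log_2\eta^{-1}).$$
Thus the process ends with at most $n^{m_0}$ intervals, each having $N(I)=0$. By proposition \ref{base},
$$\int_{I_0}\int|u|^4dx\,dt\le n^{m_0}\le\exp(CM^C).\quad\Box$$

\noindent\emph{Proof of theorem \ref{sobolev}:} Let $\delta\le\delta_0$ be small depending on $s$, and let $\eta=c_sM^{-550}$ with $c_s$ small depending on $\delta$. Rescale so that $\|u_0\|_{\dot H^s}^2=\eta^{2s+1}$. Then $\mu_0\{|\xi|\ge\eta\}\le\eta$. The function $a(t)=\sup_{N\ge1}\alpha(N,0;[-t,t])$ is continuous and $a(0)=0$. If $a(t)\le\delta$, then theorem \ref{rigid}, applied at each $N_1\ge1$, gives $a(t)\le\delta/2$. Hence (\ref{hyp}) holds on every interval $[-t,t]$.

Take $t_0=0$. By (\ref{env}), $\beta_N\lesssim M^{1/2}N^{-1/4}+\eta^{1/2}$. So $\beta_N^2\le\delta$ for $N\ge N_0=C_sM^2$. For these $N$, (\ref{r2}) reads
$$N^sb_N\lesssim N^sc_N+\delta\sum_{K\ge N/8}(N/K)^{s+1/2}K^sb_K.$$
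For $N<N_0$ we have $b_N\lesssim M^{1/2}$. By Schur's test and the smallness of $\delta$,
$$\|u(\pm t)\|_{\dot H^s}\lesssim_s\|N^sb_N\|_{\ell^2}\lesssim_sM^{1/2}N_0^s=M^{1/2}N_0^s\eta^{-s-1/2}\|u_0\|_{\dot H^s}.$$
The resulting inequality is scale invariant. $\Box$

\section{Radial solutions}
Let $u$ be radial. Put $f(t,y)=u(t,(e^y,0))$ and $g=e^yf$ for $y\in\R$. A prime denotes $\partial=\partial_y$, a dot denotes $\partial_t$, and norms are taken in $y$. Then
\begin{equation}\label{geq}
i\dot g=-e^{-y}f''+|f|^2g,\qquad\|g\|_2^2\le\frac M{2\pi},\qquad\frac1{2\pi}\int_{\R^2}|u|^4dx=\int e^{-2y}|g|^4dy=:S(t).
\end{equation}
As $y\to-\infty$, $f$ is bounded and its derivatives are $O(e^{2y})$. Let $B=\int_IS\,dt$. We will prove $B\lesssim M^2$. Together with the small data estimate of theorem \ref{local}, this gives theorem \ref{radial}.

Let $R_0=C_0M$ with $C_0$ large. For $\kappa\ge R_0$ put $\epsilon=M/\kappa$, so that $\kappa^{-1}\le\epsilon\le C_0^{-1}$. The operators $(\kappa\pm\partial)^{-1}$ map $L^2$ to $L^\infty$ with norm $(2\kappa)^{-1/2}$. By the contraction principle, the system
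$$p=(\kappa-\partial)^{-1}(\theta g),\qquad q=(\kappa+\partial)^{-1}(\theta\bar g),\qquad\theta=\sqrt{1-2pq}$$
has a unique solution with $\|p\|_\infty,\|q\|_\infty\le\epsilon^{1/2}$. The functions $p,q\in H^1$ depend smoothly on $g\in L^2$. We have $\theta=1+O(\epsilon)$ and $\theta'=gq-\bar gp$. The functions $X=e^{-y}p$ and $Y=e^{-y}q$ are bounded and satisfy
\begin{equation}\label{XY}
\theta f=(\kappa-1)X-X',\qquad\theta\bar f=(\kappa+1)Y+Y'.
\end{equation}
It follows that $\theta-1$, $\theta'$, $X'$ and $Y'$ are $O(e^{2y})$ as $y\to-\infty$, which justifies the integrations by parts below. Define
$$\mathcal A_\kappa=\int\frac{2\bar gp}{1+\theta}dy,\qquad\E_\kappa^2=\int\frac{|\widehat{f'}(\zeta)|^2}{\kappa^2+\zeta^2}d\zeta,\qquad Z_\kappa=\kappa\big\|e^{-y}|p|^2\big\|_2.$$

\begin{lemma}\label{ident}
$\displaystyle\dot{\mathcal A}_\kappa=i\int\frac{2X'Y'+(\kappa^2-1)e^{-2y}(1-\theta)^2}\theta\,dy.$
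\end{lemma}

\noindent\emph{Proof:} Let $m=p/(1+\theta)$. Then $2qm=1-\theta$, and
$$m'=\kappa m-\tfrac12g+\bar gm^2,\qquad q'+(\kappa+2\bar gm)q=\bar g.$$
Differentiating the first equation in time gives $(q\dot m)'=\bar g\dot m-\frac12q\dot g+qm^2\dot{\bar g}$. Since $\mathcal A_\kappa=2\int\bar gm$ and $2m-2qm^2=p$, we obtain $\dot{\mathcal A}_\kappa=\int(q\dot g+p\dot{\bar g})$. By (\ref{geq}),
$$\dot{\mathcal A}_\kappa=i\int\big(X'\bar f'-Y'f'-|f|^2\theta'\big)dy.$$
Write $\kappa_\pm=\kappa\pm1$. By (\ref{XY}) the integrand equals
\begin{align*}
&\big(\kappa_-X\bar f+\kappa_+Yf-\theta|f|^2\big)'-\kappa_-X'\bar f-\kappa_+Y'f\\
&\qquad=\Big(\frac{\kappa_-\kappa_+XY+X'Y'}\theta\Big)'+\frac{2X'Y'-\kappa_-\kappa_+(XY)'}\theta\\
&\qquad=\Big(\frac{X'Y'}\theta\Big)'+\frac{2X'Y'}\theta+(\kappa^2-1)XY\Big(\frac1\theta\Big)'.
\end{align*}
Finally $XY=\frac12e^{-2y}(1-\theta^2)$, so $XY(1/\theta)'=e^{-2y}\big((1-\theta)^2/(2\theta)\big)'$. Integrate by parts. $\Box$

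\begin{lemma}\label{coer}
We have $\|X'\|_2\lesssim\E_\kappa+Z_\kappa$, and
$$\im\dot{\mathcal A}_\kappa\ge(\kappa-1)\E_{\kappa-1}^2-(\kappa+1)\E_{\kappa+1}^2+\tfrac12Z_\kappa^2-C\frac M\kappa\E_\kappa^2,$$
with $C$ independent of $C_0$.
\end{lemma}

\noindent\emph{Proof:} Write $\E=\E_\kappa$, $Z=Z_\kappa$ and $D=\|X'\|_2+\|Y'\|_2$. Comparing the second equation of (\ref{XY}) with the conjugate of the first gives $Y=(1+O(\epsilon))\bar X+O(\kappa^{-1}(|X'|+|Y'|))$. Since $p\bar X=e^{-y}|p|^2$,
\begin{equation}\label{pY}
\kappa\big\|pY-e^{-y}|p|^2\big\|_2\lesssim\epsilon Z+\epsilon^{1/2}D.
\end{equation}
The second term in lemma \ref{ident} has integrand $\kappa^2(pY)^2(1+O(\epsilon))$. By (\ref{pY}) the real part of its integral is at least $\frac34Z^2-C\epsilon D^2$.

Let $X_0=(\kappa-1-\partial)^{-1}f$ and $Y_0=(\kappa+1+\partial)^{-1}\bar f$. Then $\|X_0'\|_2+\|Y_0'\|_2\lesssim\E$ and $e^y(|X_0|+|Y_0|)\lesssim\epsilon^{1/2}$. Also
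$$X'-X_0'=\partial(\kappa-1-\partial)^{-1}\big((\theta-1)((\kappa-1)X_0-X_0')\big),$$
and so
$$\|X'-X_0'\|_2\le\|((\theta-1)X_0)'\|_2+\|(\theta-1)X_0'\|_2\lesssim\epsilon\E+\epsilon^{1/2}\|e^{-y}\theta'\|_2.$$
The same bound holds for $Y'-Y_0'$. Now $-e^{-y}\theta\theta'=qX'+pY'+2pY$, so (\ref{pY}) gives $\|e^{-y}\theta'\|_2\lesssim\epsilon^{1/2}(D+Z)$. For large $C_0$ it follows that
$$D\lesssim\E+Z,\qquad\|X'-X_0'\|_2+\|Y'-Y_0'\|_2\lesssim\epsilon(\E+Z).$$
Hence $\int X'Y'/\theta=\int X_0'Y_0'+O(\epsilon(\E^2+Z^2))$. By Plancherel's theorem,
$$2\re\int X_0'Y_0'=\re\int\frac{2|\widehat{f'}(\zeta)|^2\,d\zeta}{(\kappa-1-i\zeta)(\kappa+1-i\zeta)}=(\kappa-1)\E_{\kappa-1}^2-(\kappa+1)\E_{\kappa+1}^2.\quad\Box$$

\begin{proposition}\label{smooth}
For all $R\ge R_0$, $\int_I\E_R^2\,dt\lesssim M/R$. Moreover, there is $\kappa\ge R_0$ with $\kappa\sim M$ and $\int_I(Z_\kappa^2+\|X'\|_2^2)dt\lesssim1$.
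\end{proposition}

\noindent\emph{Proof:} Let $\kappa_j=R+1+2j$ for $j\ge0$. Since $\theta=1+O(\epsilon)$,
$$\im\mathcal A_\kappa=\int\frac\zeta{\kappa^2+\zeta^2}|\hat g(\zeta)|^2d\zeta+O(M^2\kappa^{-2}).$$
Therefore $\sum_j|\im\mathcal A_{\kappa_j}|\lesssim M$ at every time. Let $H=\sup_{R\ge R_0}R\int_I\E_R^2dt$, which is finite because $\E_R\le\|f'\|_2/R$. Integrate lemma \ref{coer} over $I$ and sum over $\kappa=\kappa_j$. The first two terms telescope, and we get
$$R\int_I\E_R^2dt+\frac12\sum_j\int_IZ_{\kappa_j}^2dt\le CM+CMH\sum_j\kappa_j^{-2}\le CM+\frac{C'H}{C_0}.$$
Fix $C_0\ge2C'$. Taking the supremum in $R$ gives $H\lesssim M$. Then with $R=R_0$, some $j\le M$ has $\int_IZ_{\kappa_j}^2dt\lesssim1$. The bound for $X'$ follows from lemma \ref{coer}. $\Box$\vspace{3mm}

\noindent This will control the region $|g|\lesssim M$. For larger values of $g$ we use a one dimensional interaction Morawetz estimate. Fix $0\le\psi\in C_c^\infty(-1,1)$ with $\int\psi=1$, and let $\psi_\kappa(y)=\kappa\psi(\kappa y)$.

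\begin{lemma}\label{mor}
Let $\kappa\ge R_0$, $h=\psi_\kappa*f$ and $v=e^yh$. Then
$$\int_I\|e^{-y}(|v|^2)'\|_2^2\,dt\lesssim\kappa M(M+B).$$
\end{lemma}

\noindent\emph{Proof:} We have $v=k*g$ with $k=e^y\psi_\kappa$. Thus $\|v\|_2^2\le M$, $\|v\|_\infty^2\lesssim\kappa M$ and $\|v'\|_2\lesssim\kappa M^{1/2}$. By (\ref{geq}),
$$i\dot v=-e^{-y}(h+h_1)''+k*(|f|^2g),\qquad h_1=((e^{2y}-1)\psi_\kappa)*f.$$
By Plancherel's theorem, $\|h_1'\|_2+\kappa^{-1}\|h'\|_2+\kappa^{-2}\|h''\|_2\lesssim\E_\kappa$. Let
$$J=\im(\bar vv'),\qquad\phi(y)=\int_{-\infty}^y|v|^2,\qquad\Psi(y)=\int_y^\infty J,\qquad\mathcal I=\int\phi J\,dy.$$
Then $0\le\phi\le M$, $|\phi'|+|\Psi|\lesssim\kappa M$ and $|\mathcal I|\lesssim\kappa M^2$. Put
$$\Theta=e^{-y}(2\phi v'+\phi'v+2i\Psi v)=2\phi h'+(2\phi+\phi'+2i\Psi)h.$$
Differentiating $\mathcal I$ and integrating by parts,
$$\dot{\mathcal I}=\re\langle i\dot v,e^y\Theta\rangle=\re\langle h',\Theta'\rangle+\re\langle h_1',\Theta'\rangle+\re\langle k*(|f|^2g),e^y\Theta\rangle.$$
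Let $\rho=|h|^2$. Then $\phi'=e^{2y}\rho$, $J=e^{2y}\im(\bar hh')$ and $e^{-y}(|v|^2)'=e^y(\rho'+2\rho)$. The first term is
$$\int\Big(2\phi|h'|^2+e^{2y}\rho'(\rho'+2\rho)\Big)dy\ge\tfrac12\|e^{-y}(|v|^2)'\|_2^2-CS.$$
For the second term, $|\Theta'|\lesssim M|h''|+\kappa M|h'|+|v|^2|h|$. Hence $\|\Theta'\|_2\lesssim\kappa^2M\E_\kappa+(\kappa MS)^{1/2}$, and this term is $O(\kappa^2M\E_\kappa^2+S)$. For the third term, $\|e^{y/2}k*(|f|^2g)\|_{4/3}\lesssim S^{3/4}$ and $\|e^{y/2}\Theta\|_4\lesssim\kappa MS^{1/4}$, so it is $O(\kappa MS)$. Integrate over $I$ and use proposition \ref{smooth}. $\Box$\vspace{3mm}

\noindent\emph{Proof of theorem \ref{radial}:} We split $B=\int_I\int|f|^2|g|^2dy\,dt$ according to the size of $|g|$. Let $C_1\ge C_0$ be a large constant, on which the implicit constants below do not depend.

First take the set $|g|\le C_1M$, and the value $\kappa\sim M$ given by proposition \ref{smooth}. By (\ref{XY}), $|f|\lesssim\kappa|X|+|X'|$. According to which term is larger, either $|f|^2|g|^2\lesssim\kappa^4e^{-2y}|p|^4$ or $|f|^2|g|^2\lesssim C_1^2M^2|X'|^2$. So this set contributes $O(C_1^2M^2)$.

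Next take the set $\Lambda<|g|\le2\Lambda$, where $\Lambda\ge C_1M$. Define $h$ and $v$ as in lemma \ref{mor}, with $\kappa=\Lambda^3/M^2\ge R_0$. Where $|v|\le\Lambda/2$ we have $|f|\le2|f-h|$. Since $\|f-h\|_2\lesssim\E_\kappa$, these points contribute
$$\lesssim\Lambda^2\int_I\E_\kappa^2dt\lesssim\frac{\Lambda^2M}\kappa=\frac M\Lambda M^2.$$
Now suppose $|v(y)|>\Lambda/2$, and let $l=8M/\Lambda^2\le1$. Since $\|v\|_2^2\le M$, some point of $[y,y+l]$ has $|v|^2\le\Lambda^2/8$. Therefore
$$e^{-y}|g(y)|^2\lesssim\int_y^{y+l}e^{-z}\,\big|(|v|^2)'(z)\big|\,dz.$$
By Young's inequality and lemma \ref{mor}, these points contribute $\lesssim l^2\kappa M(M+B)\sim\frac M\Lambda(M+B)$.

Summing over $\Lambda=2^jC_1M$, $j\ge0$, gives
$$B\lesssim C_1^2M^2+C_1^{-1}(M^2+B).$$
Since $B$ is finite, taking $C_1$ large proves $B\lesssim M^2$. $\Box$

\end{document}
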